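\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\title{Conformal invariance of critical $O(2)$ loops\\ via their height function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The loop $O(2)$ model on the honeycomb lattice describes the XOR loops of two spin configurations whose domain walls may not overlap. Its loops are the level lines of an integer-valued height function. We prove that at Nienhuis' critical point $x=1/\sqrt2$, in every Jordan domain, the collection of all loops converges as curves to the nested conformal loop ensemble $\CLE_4$. The height function converges jointly with the loops, which become the level lines of the limiting Gaussian free field. Our starting point is a recent theorem stating that, in smooth domains, the height function converges weakly to some multiple of this field. We show that this weak convergence forces the contour lines to converge, and that the multiple is $\sqrt{2/\pi}$.
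\end{abstract}

\section{Introduction}

Take two spin configurations on the faces of the honeycomb lattice and draw their domain walls, one in red and one in blue. Give weight $x$ to each edge carrying one colour and weight $y$ to each edge carrying both. This is the \emph{Ashkin--Teller model} on the triangular lattice. The edges carrying one colour are the domain walls of the product of the spins, known as \emph{XOR loops}. When $y=x^2$, the two configurations are independent Ising models. When $y=0$, red and blue loops are disjoint, and a family of XOR loops has weight
\begin{equation}\label{eq:weight}
2^{\#\text{loops}}\;x^{\#\text{edges}}.
\end{equation}
This is the \emph{loop $O(2)$ model}.

In both cases the loops are level lines of a height function. For $y=x^2$, Boutillier and de Tili\`ere \cite{BdT} obtain this from a bipartite dimer model, whose height function converges at criticality to a Gaussian free field. They point out what separates this from a theorem on the loops, as conjectured by Wilson \cite{Wilson}: convergence as a random distribution does not by itself give convergence of contour lines.

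We overcome this obstacle for the critical loop $O(2)$ model. Nienhuis \cite{Nienhuis} located the critical point of the loop $O(n)$ model at $x_c(n)=(2+\sqrt{2-n})^{-1/2}$. The critical loops are conjectured to have a conformally invariant limit, which for $n=2$ is $\CLE_4$ \cite{KN,Smirnov,Sheffield}. We prove this conjecture for $n=2$. \emph{Throughout the paper, $x=x_c(2)=1/\sqrt2$.}

The faces of the honeycomb lattice of mesh $\delta$ are called \emph{sites}; they form a triangular lattice. A finite set of sites $\Omega$ is \emph{filled} if its complement is connected. The loop $O(2)$ model in $\Omega$ gives the weight \eqref{eq:weight} to families of disjoint loops enclosing only sites of $\Omega$. Give each loop $\ell$ an independent fair sign $\epsilon_\ell$. The \emph{height function} is
\[
h=\sum_\ell\epsilon_\ell\,\mathbf 1_{\Int\ell},\qquad\text{and we write}\quad h(f)=\int hf .
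\]

Let $N_\rho(X)$ be the $\rho$-neighbourhood of $X$. Filled sets $\Omega_\delta$ \emph{approximate} a bounded Jordan domain $D$ if, for every compact $K\subset D$ and every $\rho>0$, we have $K\subset\Omega_\delta\subset N_\rho(D)$ for small $\delta$. Here and below, a planar set is identified with the sites it contains. Two families of signed loops are \emph{$\varepsilon$-close} if there is a partial matching between them, covering all loops of diameter greater than $\varepsilon$, in which matched loops have the same sign and are within $\varepsilon$ in the uniform distance modulo reparametrization.

Let $\Phi$ be the Gaussian free field in $D$ with zero boundary values and covariance $G_D(z,w)\sim\frac1{2\pi}\log\frac1{|z-w|}$. Put $\lambda=\sqrt{\pi/8}$. Let $\LL(\Phi)$ be the nested $\CLE_4$ formed by the level lines of $\Phi$, each signed according to the jump $\pm2\lambda$ across it; see Appendix~\ref{app}.

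\begin{thm}\label{thm:main}
Let $\Omega_\delta$ approximate a bounded Jordan domain $D$. Let $\LL_\delta$ be the signed loops of the critical loop $O(2)$ model in $\Omega_\delta$, and let $h_\delta$ be its height function. Then, in law as $\delta\to0$,
\[
(h_\delta,\LL_\delta)\longrightarrow\Bigl(\sqrt{2/\pi}\;\Phi,\ \LL(\Phi)\Bigr).
\]
The first coordinate converges against any finite family of smooth test functions, and the second in the matching topology above. In particular, the loops converge to nested $\CLE_4$.
\end{thm}

\begin{center}\textbf{Outline}\end{center}

\textbf{Section~\ref{sec:spin}} states our two inputs on the lattice model. The first is the positive association and circuit estimate of \cite{DGPS}. The second is the convergence of the height function to $\sigma\Phi$ in smooth domains, for some unspecified $\sigma>0$, proved in the preprint \cite{OAI1}. We then derive crossing estimates and tightness.

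\textbf{Section~\ref{sec:height}} extends the convergence of the height function to Jordan domains, by coupling the loops of two nested domains.

\textbf{Section~\ref{sec:boundary}} contains the main estimate: large clusters do not come close to the boundary, however rough it is. The Green function bounds the expected number of boxes that a cluster visits at a given conformal depth, uniformly in the depth. The cluster then dies out like a critical branching process. The difficulty is that the boundaries we need are drawn by the model itself, and might have double points at every scale. Such a domain cannot be approximated from outside by smooth ones. We first treat simple arcs of the boundary, one side at a time. This allows us to thicken these arcs at no cost, which brings us back to smooth domains.

\textbf{Section~\ref{sec:simple}} deduces that the limiting loops are simple and disjoint.

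\textbf{Section~\ref{sec:limit}} shows that the outermost loops form a two-valued set of the limiting field, with values $\pm1/\sigma$. Disjointness gives $1/\sigma\ge2\lambda$, and independence of the signs gives $1/\sigma\le2\lambda$.

\begin{rem}[Earlier work]
The critical loop $O(n)$ model has macroscopic loops for $n\in[1,2]$ \cite{DGPS}. For $n=2$ and $x\in[1/\sqrt2,1]$, the height function has logarithmic variance \cite{GM,GL} and a Gaussian limit \cite{OAI1}. To our knowledge, convergence of the critical loops to a conformal loop ensemble was previously known only in the Ising case $n=1$; see \cite{BH}.

Identifying loops as local sets of a limiting free field, with the help of non-touching estimates, is the strategy of Duminil-Copin, Lis and Qian \cite{DLQ1,DLQ2} for double random currents. It rests on the theory developed in \cite{SS,ASW,AS}. Passing from a bounded first moment to extinction is a classical device, and our Lemma~\ref{lem:extinction} is in the spirit of the boundary estimate of \cite{DLQ2}. On the square lattice, limits of this kind have recently been obtained for the four-state random-cluster model \cite{ADHLM2}, following \cite{ADHLM1}, for Ashkin--Teller currents \cite{OAI2}, and for double dimers \cite{OAI3}. None of these four results is used here.
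\end{rem}

\begin{rem}[Scope]
Theorem~\ref{thm:main} relies on the preprint \cite{OAI1}, through Theorem~\ref{thm:gff} only. Our proof needs the monotonicity of \cite{DGPS}, which requires $2x^2\le1$. It therefore does not cover $x\in(1/\sqrt2,1]$, nor the case $y=x^2$ of Wilson's conjecture.
\end{rem}

\section{The loop $O(2)$ model as a spin model}\label{sec:spin}

\subsection{Definitions and known results}

Consider configurations $\xi$ of $\pm$ spins on the sites, constant outside a finite set. The edges separating opposite spins form disjoint loops. For a finite set of sites $U$ and a configuration $\tau$, let $\mu_U^\tau$ be the measure with weight \eqref{eq:weight} on configurations equal to $\tau$ outside $U$. Conditioning such a measure on some of the spins gives a measure of the same form. The family is invariant under flipping all spins.

We write $\mu_U$ when $\tau\equiv-$. If $\Omega$ is filled, the loops under $\mu_\Omega$ are those of the loop $O(2)$ model in $\Omega$.

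We write $X\lr Y$ if a path of $+$ sites joins $X$ to $Y$. For a disc $B$, the concentric disc $t$ times as large is $tB$. The annulus of centre $z$ and radii $s<t$ is $A(z,s,t)$. A path \emph{crosses} it if it joins a neighbour of the inner disc to a neighbour of the exterior.

\begin{thm}[\cite{DGPS}]\label{thm:dgps}$\,$
\begin{itemize}
\item Every $\mu_U^\tau$ is positively associated, and is stochastically increasing in $\tau$.
\item There are $c_0>0$ and $s_0<\infty$ such that the following holds for $s\ge s_0\delta$, $A=A(z,s,3s)$ and every $\tau$. With $\mu_A^\tau$-probability at least $c_0$, the annulus $A$ contains a $+$ circuit and a $-$ circuit surrounding its inner disc.
\end{itemize}
\end{thm}

The second point is stated in \cite{DGPS} as the existence of a surrounding loop in a hexagonal annulus of ratio $2$, under any boundary condition. Such an annulus fits inside $A$, and the two sides of the loop are the two circuits. By the first point, $\mu_\Omega$ is stochastically increasing in $\Omega$.

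Call a bounded Jordan domain \emph{smooth} if its boundary is $C^2$. For each smooth $D$, fix lattice approximations $D_\delta\subset D$ whose boundary curves converge uniformly to $\partial D$.

\begin{thm}[\cite{OAI1}, case $x=1/\sqrt2$]\label{thm:gff}
There is a constant $\sigma>0$ such that, for every smooth $D$, the height function in $D_\delta$ converges in law, as a random distribution, to $\sigma\Phi$.
\end{thm}

In \cite{OAI1}, $h$ is described as an integer Lipschitz function with zero boundary values and a factor $x$ for each edge on which it changes. Summing over the signs $\epsilon_\ell$ shows that this is the same law.

\subsection{Screening by a monochromatic wall}

Let $k_+$ and $k_-$ be the numbers of $+$ and $-$ clusters. Clusters and loops are the vertices and edges of a tree, so there are $k_++k_--1$ loops. By Euler's formula, $k_+-k_-$ is, up to a constant, a sum of terms attached to the sites, edges and triangles of the triangular lattice. Hence
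\begin{equation}\label{eq:euler}
\mu_U^\tau(\xi)\propto4^{k_+(\xi)}\,w(\xi),
\end{equation}
where $w$ is a product of local factors involving only the spins of $U$ and of its neighbours.

This gives the \emph{Markov property}: if all neighbours of $U$ outside $U$ have spin $-$ in $\tau$, then $\mu_U^\tau$ restricted to $U$ is $\mu_U$, and the connected components of $U$ are independent.

\begin{lem}\label{lem:screen}
There is $c_1>0$ with the following property. Let $A=A(z,s,t)$ with $s\ge s_0\delta$, and let $U\subset A$. Suppose that every site of $A\setminus U$ adjacent to $U$ has spin $-$ in $\tau$. Then
\[
\mu_U^\tau(\text{a $+$ path of $U$ crosses $A$})\le(1-c_1)^{\lfloor\log_3(t/s)\rfloor}.
\]
In particular this is at most $C(s/t)^\alpha$, for absolute constants $C,\alpha>0$.
\end{lem}

\begin{proof}
By successive conditioning on disjoint annuli, it suffices to treat $t=3s$. By monotonicity, we may raise to $+$ all spins outside $A$, within a very large disc. Let $\tau'$ be obtained from this $\tau$ by also setting every spin of $A\setminus U$ to $-$.

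The neighbours of $U$ have the same spins in $\tau$ and $\tau'$. Those with spin $+$ lie in the inner disc or in the exterior of $A$. So the only relevant difference between $\tau$ and $\tau'$ is whether these two $+$ regions are already connected. By \eqref{eq:euler}, the density of $\mu_U^\tau$ with respect to $\mu_U^{\tau'}$ on $U$ is at least $1/4$.

Now $\mu_U^{\tau'}$ is the measure in $A$ conditioned on $A\setminus U$ being $-$. By Theorem~\ref{thm:dgps}, it gives probability at least $c_0$ to a $-$ circuit, which blocks all crossings. Take $c_1=c_0/4$.
\end{proof}

The lemma also holds with the colours exchanged. Under $\mu_\Omega$ it applies to every annulus, with $U=\Omega\cap A$. We call this case the \emph{one-arm bound}.

\begin{lem}\label{lem:compare}$\,$
\begin{itemize}
\item \emph{(Removal.)} For all sets of sites $X,Y,Z$,
\[
\mu_\Omega(Y\lr Z)\le\mu_\Omega(Y\lr X)+\mu_{\Omega\setminus X}(Y\lr Z).
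\]
\item \emph{(Localization.)} Let $B$ be a disc of radius at least $s_0\delta$. Suppose that every site of $3B\setminus U$ adjacent to $U$ has spin $-$ in $\tau$. Let $E$ be the event that $U\cap B$ contains a $+$ path from a prescribed family of paths. Then
\[
\mu_U^\tau(E)\le c_1^{-1}\mu_{U\cap3B}(E).
\]
\end{itemize}
\end{lem}

\begin{proof}
For the first point, reveal $X$, the $+$ clusters meeting $X$, and their neighbours. If these clusters avoid $Y$, a connection from $Y$ to $Z$ uses only the unrevealed set $U'\subset\Omega\setminus X$. Its conditional law is $\mu_{U'}$, which is dominated by $\mu_{\Omega\setminus X}$.

For the second, let $F$ be the event that no $+$ path of $U$ crosses $3B\setminus B$. Lemma~\ref{lem:screen} gives $\mu_U^\tau(E\cap F)\ge c_1\mu_U^\tau(E)$. Reveal the spins outside $3B$, the $+$ sites of $U\cap3B$ joined within $U\cap3B$ to a $+$ site outside $3B$, and the neighbours of all these $+$ sites. On $F$, none of these $+$ sites lies in $B$. The unrevealed part of $U\cap3B$ has only $-$ neighbours. As before, $\mu_U^\tau(E\cap F)\le\mu_{U\cap3B}(E)$.
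\end{proof}

\subsection{Crossings and tightness}

Let $n(z,w)$ be the number of loops surrounding both $z$ and $w$.

\begin{lem}\label{lem:cross}
Let $\Omega$ be contained in a fixed bounded set. The following hold under $\mu_\Omega$, uniformly in $\Omega$ and $\delta$.
\begin{itemize}
\item For $t\ge4s$ and $s\ge s_0\delta$, the probability that $2j$ disjoint arcs of loops cross $A(z,s,t)$ is at most $\min(1-c_1,C(s/t)^\alpha)^j$.
\item $\|n(z,w)\|_{L^2}\le C\bigl(1+\bigl|\log|z-w|\bigr|\bigr)$.
\item The loops are tight for the matching topology.
\end{itemize}
\end{lem}

\begin{proof}
Each crossing arc is lined by a $+$ path on one side and by a $-$ path on the other. So, enlarging $s_0$ if necessary, $2j$ arcs give $j$ distinct crossing $+$ clusters of the configuration restricted to $A(z,1.1s,0.9t)$. Reveal the clusters touching the inner disc one at a time, together with their neighbours. Each time a crossing cluster has been found, Lemma~\ref{lem:screen} bounds the probability of finding another. This proves the first point.

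A loop surrounding $z$, of diameter in $[s,2s]$, crosses one of boundedly many annuli of radii $s/20$ and $s/5$. The number of such loops therefore has a bounded second moment; this is trivial if $s=O(\delta)$. Summing over dyadic $s\ge|z-w|/2$ gives the second point.

In the same way, the number of loops of diameter at least $\varepsilon$ is tight. The first point is also the hypothesis of the Aizenman--Burchard theorem \cite{AB}, which provides a tight common modulus of continuity for all loops.
\end{proof}

\section{The height function in Jordan domains}\label{sec:height}

Since the signs are independent,
\begin{equation}\label{eq:cov}
\EE[h(f)h(g)]=\iint f(z)g(w)\,\EE n(z,w)\,dz\,dw .
\end{equation}
Moreover $\EE h(f)^4\le3\,\EE\bigl(\iint f(z)f(w)n(z,w)\,dz\,dw\bigr)^2$. For bounded $f$, Lemma~\ref{lem:cross} thus has three consequences, all uniform in $\delta$:
\begin{itemize}
\item the fourth moment of $h(f)$ is bounded;
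\item its variance is small if $f$ is supported on a set of small area;
\item the loops of diameter less than $\eta$ contribute to it a term whose variance tends to $0$ with $\eta$.
\end{itemize}
By the first two, Theorem~\ref{thm:gff} extends to all smooth test functions on the plane, and covariances converge.

For a filled set $\Omega$, put $V(\Omega)=\EE h(1)^2=\EE\sum_\ell|\Int\ell|^2$, where $|\cdot|$ denotes area.

\begin{lem}\label{lem:coupling}
Let $\Omega\subset\Omega'$ be filled. Their height functions $h,h'$ can be coupled so that, for every bounded $f$,
\[
\EE\bigl(h'(f)-h(f)\bigr)^2\le2\|f\|_\infty^2\bigl(V(\Omega')-V(\Omega)\bigr).
\]
In particular, $V(\Omega)\le V(\Omega')$.
\end{lem}

\begin{proof}
Couple $\mu_\Omega$ and $\mu_{\Omega'}$ monotonically and keep only the outermost loops. Each outermost loop of $\Omega$ is enclosed by, or equal to, an outermost loop of $\Omega'$.

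Let $\Omega_1$ be the set of sites lying inside an outermost loop of $\Omega$ and not adjacent to it. Define $\Omega_1'$ likewise. These sets are filled and $\Omega_1\subset\Omega_1'$. By the Markov property with colours exchanged, the remaining loops have the laws of the models in $\Omega_1$ and $\Omega_1'$. Iterating, we obtain a coupling in which every loop of $\Omega$ lies within a loop of $\Omega'$ of the same nesting depth.

Consider a loop $\ell'$ of $\Omega'$, enclosing area $a'$. Let $a_1\ge a_2\ge\dots$ be the areas enclosed by the loops of $\Omega$ of the same depth within it, with $a_1=0$ if there are none. Give the largest of these loops the sign of $\ell'$, and choose all other signs independently. This group contributes to the conditional variance of $h'(f)-h(f)$ at most $\|f\|_\infty^2$ times
\[
(a'-a_1)^2+\sum_{i\ge2}a_i^2\le2(a'-a_1)^2\le2a'(a'-a_1)\le2\Bigl(a'^2-\sum_ia_i^2\Bigr).
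\]
Here we used $\sum_ia_i\le a'$. Now sum over $\ell'$.
\end{proof}

\begin{prop}\label{prop:jordan}
If $\Omega_\delta$ approximates a bounded Jordan domain $D$, then $h_\delta(f)\to\sigma\Phi(f)$ in law for every smooth $f$.
\end{prop}

\begin{proof}
Choose smooth domains $D^-\Subset D\Subset D^+$, bounded by level curves of the interior and exterior conformal maps of $\partial D$. By Carath\'eodory's kernel theorem \cite{Pom}, both Green functions tend to $G_D$ as these curves tend to $\partial D$. For small $\delta$ we have $D^-_\delta\subset\Omega_\delta\subset D^+_\delta$. Thus
\[
\limsup_{\delta\to0}\bigl(V(\Omega_\delta)-V(D^-_\delta)\bigr)\le\sigma^2\iint(G_{D^+}-G_{D^-}),
\]
which can be made arbitrarily small. Conclude with Lemma~\ref{lem:coupling} and Theorem~\ref{thm:gff} in $D^-$.
\end{proof}

\section{Large clusters avoid the boundary}\label{sec:boundary}

In this section the sets $\Omega_\delta$ need not be filled, and $\delta$ may run along any sequence tending to $0$. A probability depending on $\rho$ and $\delta$ is called \emph{negligible} if it tends to $0$ under $\lim_{\rho\to0}\limsup_{\delta\to0}$.

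\subsection{From the Green function to extinction}

Put $C_0=\sigma^2/c_0^2$.

\begin{defi}
A bounded simply connected domain $O$ \emph{controls} $(\Omega_\delta)$ if the following holds. For all closed discs $B,B'$ with centres $z,z'$ such that $4B$ and $4B'$ are disjoint subsets of $O$,
\[
\limsup_{\delta\to0}\mu_{\Omega_\delta}(B\lr B')\le C_0\,G_O(z,z').
\]
\end{defi}

\begin{lem}\label{lem:first}
If $D$ is smooth and all $\Omega_\delta$ lie in a fixed compact subset of $D$, then $D$ controls $(\Omega_\delta)$.
\end{lem}

\begin{proof}
By monotonicity, we may replace $\Omega_\delta$ by $D_\delta$. Suppose that $B\lr B'$, and that $3B\setminus B$ and $3B'\setminus B'$ both contain surrounding $+$ circuits. The two circuits then belong to one cluster, whose outer boundary surrounds $\frac12B$ and $\frac12B'$. By Theorem~\ref{thm:dgps},
\[
c_0^2\,\mu_{D_\delta}(B\lr B')\le\EE n(u,u')\qquad\text{for }u\in\tfrac12B,\ u'\in\tfrac12B'.
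\]
Average this against smooth radial probability densities. By \eqref{eq:cov}, the convergence of covariances and the mean value property, the right-hand side tends to $\sigma^2G_D(z,z')$.
\end{proof}

\begin{lem}\label{lem:extinction}
If $O$ controls $(\Omega_\delta)$ and $K\subset O$ is compact, then $\mu_{\Omega_\delta}(K\lr N_\rho(\partial O))$ is negligible.
\end{lem}

\begin{proof}
We may take for $K$ a closed disc $B$ with $4B\subset O$. Let $\varphi:\DD\to O$ be a conformal map sending $0$ to the centre of $B$, and put $O_j=\varphi((1-2^{-j})\DD)$.

Fix a small absolute constant $\kappa\le1/10$. By Koebe's distortion theorem, for each $j$ there are at most $C2^j$ discs $B_i$ such that:
\begin{itemize}
\item $B_i$ has its centre $w_i$ on $\partial O_j$ and radius $s_i=\kappa\dist(w_i,\partial O)$;
\item the discs $\frac12B_i$ cover $\partial O_j$, and $4B_i\subset O_{j+1}$.
\end{itemize}
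For $j$ larger than some $j_0$, the discs $4B_i$ avoid $4B$.

Reveal the spins of $B$, the $+$ sites joined to $B$ within $O_j$, and their neighbours in $O_j$. Call a revealed $+$ site \emph{active} if it has a neighbour outside $O_j$. Let $E_j$ be the event that there is an active site. The events $E_j$ decrease with $j$.

Let $Z_j$ be the number of discs $B_i$ containing an active site. For small $\delta$, these discs contain all active sites. Since $G_O(\varphi(0),w_i)\le C2^{-j}$ and $O$ controls $(\Omega_\delta)$,
\begin{equation}\label{eq:first}
\limsup_{\delta\to0}\EE Z_j\le C_1,
\end{equation}
with $C_1$ independent of $j$.

\emph{Claim.} For each $M$ there is $c_M>0$, independent of $j$, such that for small $\delta$ the following holds. Given the revealed spins, on $E_j\cap\{Z_j\le M\}$, the event $E_{j+1}$ fails with probability at least $c_M$.

To see this, let $W$ be the union of the discs $2B_i$, over those $B_i$ which contain an active site. Take $v\in\partial W\cap\partial(2B_i)$. Then $v$ is at distance at least $s_i/2$ from every disc $B_{i'}$ containing an active site. Indeed, this distance is at least $s_{i'}$. If $s_{i'}<s_i/2$, then $|w_i-w_{i'}|>s_i/(2\kappa)\ge5s_i$, and the distance exceeds $s_i$.

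Cover $\partial W$ by at most $CM$ discs $B(v,s_i/20)$ centred at such points. The annuli $A(v,s_i/10,3s_i/10)$ contain no active site. So Lemma~\ref{lem:screen} applies to the unrevealed sites of $\Omega_\delta$ in each of them. By positive association, with probability at least $c_1^{CM}$ none of them is crossed by a $+$ path of unrevealed sites. But a path realizing $E_{j+1}$, after its last revealed site, starts from an active site and leaves $W$. It therefore crosses one of these annuli. This proves the claim.

Write $q_j=\mu_{\Omega_\delta}(E_j)$. The claim and Markov's inequality give $q_j-q_{j+1}\ge c_M(q_j-\EE Z_j/M)$. Sum over $j_0\le j<J$, and use $q_j\ge q_J$ and \eqref{eq:first}:
\[
\limsup_{\delta\to0}q_J\le\frac{C_1}{M}+\frac1{c_M(J-j_0)}.
\]
For small $\rho$ and $\delta$, the event $B\lr N_\rho(\partial O)$ implies $E_J$. Let $J\to\infty$, then $M\to\infty$.
\end{proof}

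\subsection{Jordan boundaries}

\begin{lem}\label{lem:jordan}
Let $O$ be a bounded Jordan domain, and suppose that $\Omega_\delta\subset N_{o(1)}(O)$. For every $R>0$, the $\mu_{\Omega_\delta}$-probability that a $+$ path of diameter at least $R$ meets $N_\rho(\partial O)$ is negligible.
\end{lem}

\begin{proof}
Lemma~\ref{lem:first}, applied to smooth domains decreasing to $\overline O$, shows that $O$ controls $(\Omega_\delta)$. Fix $\rho'>0$. Lemma~\ref{lem:extinction} deals with paths that meet the compact set $\{z\in O:\dist(z,\partial O)\ge\rho'\}$.

Any other path stays in $N_{\rho'}(\partial O)$. Map $\partial O$ to a circle by a homeomorphism of the plane. By uniform continuity, there is a finite set $P\subset\partial O$, depending only on $O$ and $R$, such that every such path passes within distance $\varepsilon(\rho')$ of $P$, where $\varepsilon(\rho')\to0$ as $\rho'\to0$. By the one-arm bound, this has probability at most $C|P|(\varepsilon(\rho')/R)^\alpha$. Let $\rho'\to0$.
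\end{proof}

\subsection{Arbitrary boundary curves}

We now fix the following setting. The sets $\Omega_\delta$ lie in a fixed compact subset of an open disc $\BB$. The lattice paths $\Gamma_\delta$ avoid $\Omega_\delta$. Suitably parametrized by $[0,1]$, they converge uniformly to a curve $\Gamma$ with $\Gamma(0)\in\partial\BB$. Nothing is assumed about the double points of $\Gamma$.

\begin{prop}\label{prop:rough}
For every compact $K\subset\BB\setminus\Gamma$, the probability $\mu_{\Omega_\delta}(K\lr N_\rho(\Gamma))$ is negligible.
\end{prop}

We first prove this for the loop erasures of $\Gamma$. Let $t\in(0,1]$ with $\Gamma(t)\ne\Gamma(0)$. Consider closed sets $F\subset[0,t]$ containing $0$ and $t$ such that $\Gamma(a_i)=\Gamma(b_i)$ for every component $(a_i,b_i)$ of $[0,t]\setminus F$. By Zorn's lemma there is a minimal one. Making $\Gamma$ constant on each of its gaps $(a_i,b_i)$ gives a weakly monotone parametrization of a simple arc $\gamma^t\subset\Gamma$ from $\Gamma(0)$ to $\Gamma(t)$.

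\begin{lem}\label{lem:arc}
If $B$ is a closed disc disjoint from $\Gamma$, then $\mu_{\Omega_\delta}(B\lr N_\rho(\gamma^t))$ is negligible.
\end{lem}

\begin{proof}
Write $\gamma=\gamma^t$.

\emph{Step 1: erasing the loops on the lattice.} Let $r_\delta=\|\Gamma_\delta-\Gamma\|_\infty+C\delta$, with $C$ large. Choose $m_\delta\to\infty$ so slowly that $m_\delta r_\delta^\alpha\to0$. For $i\le m_\delta$, replace the part of $\Gamma_\delta$ over $(a_i,b_i)$ by a lattice path inside the disc $B(\Gamma(a_i),r_\delta)$. If there are infinitely many gaps, their lengths tend to $0$. So the resulting paths $\gamma_\delta$ converge uniformly to $\gamma$.

Let $X$ be the union of the discs used. By the one-arm bound, $\mu_{\Omega_\delta}(B\lr X)\le Cm_\delta r_\delta^\alpha\to0$. By the removal inequality of Lemma~\ref{lem:compare}, we may replace $\Omega_\delta$ by $\Omega_\delta\setminus X$. We may thus assume that $\gamma_\delta$ avoids $\Omega_\delta$.

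\emph{Step 2: separating the two sides.} By the one-arm bound, small discs around the two endpoints of $\gamma$ are connected to $B$ with small probability. By compactness, it remains to treat a neighbourhood of each other point $p\in\gamma$.

Choose $R$ so that $B(p,R)$ avoids $B$ and the endpoints of $\gamma$. The component $\gamma_p$ of $\gamma\cap B(p,R)$ containing $p$ is a crosscut. It splits $B(p,R)$ into two Jordan domains $O^1$ and $O^2$. Choose $R'\le R/8$ such that $\gamma\cap B(p,2R')\subset\gamma_p$.

For small $\rho$ and $\delta$, a connection from $B$ to $N_\rho(\gamma)\cap B(p,R')$ implies the following event $E$: some $+$ path in $B(p,R/4)$, of diameter at least $R/10$, meets $N_\rho(\gamma_p)$. Put $\Omega'_\delta=\Omega_\delta\cap B(p,3R/4)$. By localization,
\[
\mu_{\Omega_\delta}(E)\le c_1^{-1}\mu_{\Omega'_\delta}(E).
\]

Take the part of $\gamma_\delta$ that converges to $\gamma_p$. Close it by two short segments and by the circular arc of $\partial O^1$. This closed curve converges uniformly to $\partial O^1$, and it meets no lattice edge joining two sites of $\Omega'_\delta$. Its winding number is therefore constant on each component of $\Omega'_\delta$.

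Let $\Omega^1_\delta$ be the set of sites of $\Omega'_\delta$ with nonzero winding number, and let $\Omega^2_\delta$ be the rest. These two sets are not adjacent, and $\Omega^k_\delta\subset N_{o(1)}(O^k)$ for $k=1,2$. By the Markov property,
\[
\mu_{\Omega'_\delta}(E)\le\mu_{\Omega^1_\delta}(E)+\mu_{\Omega^2_\delta}(E).
\]
Since $\gamma_p\subset\partial O^1\cap\partial O^2$, both terms are negligible by Lemma~\ref{lem:jordan}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rough}]
We may assume that $\Gamma$ is not constant, as that case is the one-arm bound. The set $K$ meets finitely many components of $\BB\setminus\Gamma$. Let $O$ be one of them. It is simply connected, because $\Gamma\cup\partial\BB$ is connected. A path from $O$ to $N_\rho(\Gamma)$ meets $N_{\rho+\delta}(\partial O)$. By Lemma~\ref{lem:extinction}, it suffices to show that $O$ controls $(\Omega_\delta)$.

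Choose times $t_1,t_2,\dots$ such that the points $\Gamma(t_i)\ne\Gamma(0)$ are dense in $\Gamma$. Put
\[
T_m=\partial\BB\cup\gamma^{t_1}\cup\dots\cup\gamma^{t_m}.
\]
This set is connected, so the component $O_m$ of $\BB\setminus T_m$ containing $O$ is simply connected. The domains $O_m$ decrease, and their kernel with respect to a point of $O$ is $O$. Hence $G_{O_m}\to G_O$ on $O\times O$, off the diagonal.

Let $B,B'$ be discs as in the definition of control. The removal inequality with $X=N_\rho(T_m)$ gives
\[
\mu_{\Omega_\delta}(B\lr B')\le\mu_{\Omega_\delta}(B\lr N_\rho(T_m))+\mu_{\Omega_\delta\setminus N_\rho(T_m)}(B\lr B').
\]
The first term is negligible, by Lemma~\ref{lem:arc} and because $\Omega_\delta$ stays away from $\partial\BB$.

In the second term, only the sites in $O_m$ matter, by the Markov property. They lie in a fixed compact subset of $O_m$. Choose a smooth domain $D\Subset O_m$ containing this compact set, $4B$ and $4B'$. By Lemma~\ref{lem:first}, the upper limit of the second term is at most $C_0G_D(z,z')\le C_0G_{O_m}(z,z')$. Let $\rho\to0$, then $m\to\infty$.
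\end{proof}

\section{The limiting loops are simple and disjoint}\label{sec:simple}

From now on, $\Omega_\delta$ approximates a bounded Jordan domain $D$. Let $\BB\Subset D$ be a disc of radius $R$. A \emph{chord} is an arc of a loop whose first and last vertices lie outside $\BB$ and whose other vertices lie in $\BB$. Put $B_1=\frac1{40}\BB$, $B_2=\frac1{10}\BB$ and $B_3=\frac15\BB$.

\begin{prop}\label{prop:four}
The probability that two distinct chords contain points of $B_1$ at distance at most $\rho$ from each other is negligible.
\end{prop}

\begin{proof}
To say that a given path $S$ is a chord, with given colours on its two sides, is to prescribe the spins adjacent to $S$. Let $U^-$ and $U^+$ be the sets of sites of $\frac9{10}\BB$ that are not adjacent to $S$ and lie on its $-$ side and on its $+$ side, respectively.

Inside $\frac45\BB$, all neighbours of $U^-$ outside $U^-$ have spin $-$. So, given that $S$ is a chord and given all spins outside $U^-$, Lemmas~\ref{lem:screen} and~\ref{lem:compare} apply to $U^-$. They apply to $U^+$ with the colours exchanged. Any other chord on the $-$ side of $S$ is lined, inside $\frac45\BB$, by $+$ sites of $U^-$. We bound expected numbers of chords by summing over $S$ and conditioning on $S$ being a chord.

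\emph{Step 1: each chord has points far from the others.} Follow each chord, and \emph{mark} its first point on $\partial B_2$ after each visit to $B_1$. By Lemma~\ref{lem:cross}, the total number of marks has bounded expectation. So does the number of chords meeting $B_1$.

Fix a chord $S$ and one of its marks $v$. If another chord passes within distance $\rho'$ of $v$, then a $+$ path of $U^-$ or a $-$ path of $U^+$ crosses $A(v,2\rho',R/2)$. Given $S$, this has probability at most $C(\rho'/R)^\alpha$ for small $\delta$.

Fix $\varepsilon>0$. We can therefore choose $\rho'$ such that, with probability at least $1-\varepsilon$, every mark is at distance at least $\rho'$ from all chords other than its own. By tightness, we can also choose a compact set of curves $\mathcal K$ which contains all chords with probability at least $1-\varepsilon$.

\emph{Step 2: approaching a given chord.} Assume both events of Step 1. Suppose that a chord $S'$ has a point in $B_1$ within distance $\rho$ of a point of $S\cap B_1$, for another chord $S$. Follow $S'$ from there to its next mark.

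If $S'$ is on the $-$ side of $S$, we obtain the following event $E(S)$: a $+$ path in $U^-\cap B_3$ joins $N_{2\rho}(S)$ to a site at distance at least $\rho'/2$ from $S$. The $+$ side is symmetric. Since the expected number of chords $S$ meeting $B_1$ is bounded, it suffices to prove that
\[
\sup_{S\in\mathcal K}\PP\bigl(E(S)\mid S\text{ is a chord}\bigr)
\]
is negligible. By localization, this probability is at most $c_1^{-1}\mu_{U^-\cap3B_3}(E(S))$.

Suppose that the supremum is not negligible. Then there are $\delta_k\to0$, $\rho_k\to0$ and paths $S_k\in\mathcal K$ converging to a curve $\Gamma$, along which the last probability stays bounded below. The $-$ sites lining $S_k$ form a lattice path that avoids $U^-$ and converges to $\Gamma$. Moreover $\Gamma(0)\in\partial\BB$. This contradicts Proposition~\ref{prop:rough}, applied to the sets $U^-\cap3B_3$ and to
\[
K=\{z\in\overline{B_3}:\dist(z,\Gamma)\ge\rho'/4\}.\qedhere
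\]
\end{proof}

\begin{prop}\label{prop:simple}
In every subsequential limit of $\LL_\delta$, almost surely:
\begin{itemize}
\item the loops are pairwise disjoint Jordan curves contained in $D$, each traversed once;
\item for every $\varepsilon>0$, finitely many of them have diameter greater than $\varepsilon$.
\end{itemize}
\end{prop}

\begin{proof}
The second point is part of tightness. Every loop is lined by a $+$ path, so Lemma~\ref{lem:jordan} shows that the limiting loops avoid $\partial D$.

Realize the convergence almost surely. Suppose that two limiting loops meet at a point $p$. Or suppose that one loop visits $p$ at two times and is constant on neither of the two arcs between them. Choose a disc $\BB\Subset D$ with rational centre and radius, such that $p\in B_1$ and both loops, or both arcs, leave $\overline\BB$. The discrete configurations then have two distinct chords with points of $B_1$ at distance tending to $0$.

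By Proposition~\ref{prop:four} and Fatou's lemma, this has probability zero for each of the countably many discs. So distinct loops are disjoint, and each loop visits any of its points during a single interval of time.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

By Lemma~\ref{lem:cross} and Proposition~\ref{prop:jordan}, every sequence of meshes has a subsequence along which $(h_\delta,\LL_\delta)$ converges in law. The limit is a pair $(\sigma\Phi,\LL)$, where $\Phi$ is a Gaussian free field in $D$. Given the unsigned loops of $\LL$, their signs are independent and fair.

Let $A$ be the complement in $\overline D$ of the interiors of the outermost loops of $\LL$. Put $a=1/\sigma$. The two-valued sets $\A_{-a,b}$ and the facts (A1)--(A4) about them are recalled in Appendix~\ref{app}.

\begin{prop}\label{prop:local}
We have $a\ge\lambda$ and $A=\A_{-a,a}(\Phi)$. The label inside an outermost loop $\ell$ is $a\epsilon_\ell$.
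\end{prop}

\begin{proof}
The limiting loops are disjoint, so the outermost ones are exactly the limits of the outermost discrete loops.

Condition on the outermost discrete loops and their signs. Inside such a loop $\ell_\delta$, the function $h_\delta-\epsilon_{\ell_\delta}$ is the height function of the model in the set of interior sites not adjacent to $\ell_\delta$. These functions are independent for different loops. If $\ell_\delta$ converges to the Jordan curve $\ell$, that set of sites approximates $\Int\ell$, as one sees from winding numbers. So Proposition~\ref{prop:jordan} applies inside each of the finitely many outermost loops of diameter greater than $\eta$.

The other outermost loops, together with all the loops inside them, have diameter at most $\eta$. Their contribution to $h_\delta(f)$ has variance tending to $0$ with $\eta$, uniformly in $\delta$; see Section~\ref{sec:height}. Letting $\delta\to0$ and then $\eta\to0$ gives
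\[
\Phi=\sum_{\ell\text{ outermost}}a\epsilon_\ell\mathbf 1_{\Int\ell}+\Phi^A .
\]
Here, given the outermost loops and their signs, $\Phi^A$ is a Gaussian free field in $D\setminus A$ with zero boundary values.

Thus $A$ is a thin local set whose harmonic function takes the values $\pm a$. It contains $\partial D$. It is connected, being a decreasing intersection of sets obtained from $\overline D$ by removing finitely many Jordan domains with disjoint closures. The conclusion follows from (A1).
\end{proof}

\begin{prop}\label{prop:gap}
We have $a=2\lambda$.
\end{prop}

\begin{proof}
The outermost loops are disjoint, so $a\ge2\lambda$ by (A3). Suppose that $a>2\lambda$, and let $A'=\A_{-2\lambda,2\lambda}(\Phi)$. By (A1), $A'\subset A$.

Let $p(z,w)$ be the probability that $z$ and $w$ lie in the same component of $D\setminus A$. Define $p'(z,w)$ likewise for $A'$. For both sets the labels are conditionally independent and centred: for $A$ by construction, and for $A'$ by (A2). Decomposing the covariance of $\Phi$ along each local set gives, for almost every $(z,w)$,
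\begin{equation}\label{eq:pp}
a^2p(z,w)=G_D(z,w)-\EE G_{D\setminus A}(z,w)\ \ge\ G_D(z,w)-\EE G_{D\setminus A'}(z,w)=4\lambda^2p'(z,w).
\end{equation}

On the other hand, by the uniqueness in (A1), $A$ is obtained from $A'$ by adding a two-valued set of an independent free field inside each loop. Up to a change of sign, this set is $\A_{-(a+2\lambda),\,a-2\lambda}$. Let $\psi(t)$ be the supremum, over pairs of points of $\DD$ at hyperbolic distance at least $t$, of the probability that they lie in the same component of the complement of such a set. The hyperbolic distance $d_D$ increases when $D$ is replaced by a subdomain. Hence, by conformal invariance,
\[
p(z,w)\le p'(z,w)\,\psi(d_D(z,w)).
\]
Since $p'>0$ by (A2), comparing with \eqref{eq:pp} gives $\psi(t)\ge4\lambda^2/a^2$ for all $t$.

We show that this is false. Put $b=\min(a-2\lambda,\lambda)>0$. By (A1), $\A_{-(a+2\lambda),\,a-2\lambda}$ contains $\A_{-(2\lambda-b),\,b}$. By (A4), in $\DD$ the latter set contains a simple curve from $1$ to $-1$ which hits both boundary arcs arbitrarily close to $1$. A piece of this curve separates a neighbourhood of $1$ from $0$. So the probability that $0$ and $r$ lie in the same component tends to $0$ as $r\uparrow1$. By conformal invariance, $\psi(t)\to0$, a contradiction.
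\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:gap} gives $\sigma=1/(2\lambda)=\sqrt{2/\pi}$. By Proposition~\ref{prop:local}, the outermost signed loops of $\LL$ are the first generation of $\LL(\Phi)$.

Inside each outermost discrete loop there is an independent copy of the model, in sets approximating a Jordan domain. The same argument applies to it. By induction on the nesting depth, every generation of $\LL$ is the corresponding generation of $\LL(\Phi)$. By the second point of Proposition~\ref{prop:simple}, every loop of $\LL$ has finite depth. Hence $\LL=\LL(\Phi)$.

All subsequential limits have the same law, so the whole family converges.
\end{proof}

\begin{rem}
By \eqref{eq:cov}, the mean number of loops surrounding two points converges weakly to $\frac2\pi G_D(z,w)\sim\pi^{-2}\log\frac1{|z-w|}$. This is the $\CLE_4$ nesting rate. It is $\sqrt2$ times the rate measured in \cite{Wilson} for the XOR loops of two independent critical Ising models.
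\end{rem}

\appendix
\section{Facts about two-valued sets}\label{app}

A random closed set $A\subset\overline D$ coupled with $\Phi$ is a \emph{local set} \cite{SS} if $\Phi=\Phi_A+\Phi^A$, where $\Phi_A$ is harmonic in $D\setminus A$ and, given $(A,\Phi_A)$, the field $\Phi^A$ is a Gaussian free field in $D\setminus A$ with zero boundary values. When this harmonic function is bounded, $A$ is called \emph{thin} if the distribution $\Phi_A$ is given by integrating it over $D\setminus A$. The values of $\Phi_A$ on the components of $D\setminus A$ are called \emph{labels} when they are constant. We use four results.

\begin{itemize}
\item[(A1)] \cite[Proposition 2]{ASW} Let $a,b>0$. A thin local set with $A\cup\partial D$ connected and all labels in $\{-a,b\}$ exists if and only if $a+b\ge2\lambda$. It is then unique, and is a measurable function of $\Phi$, denoted by $\A_{-a,b}$. Its law is conformally invariant, and the set increases with $a$ and $b$.

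\item[(A2)] \cite[Proposition 1 and Section 4]{ASW} The boundaries of the components of $D\setminus\A_{-2\lambda,2\lambda}$ form a $\CLE_4$. Given these loops, the labels $\pm2\lambda$ are independent and fair. This coupling is due to Miller and Sheffield. Any two points are surrounded by a common loop with positive probability, as is clear from the loop-soup construction of \cite{SW}.

\item[(A3)] \cite[Theorem 4.1]{AS} If $2\lambda\le a+b<4\lambda$, then almost surely two distinct components of $D\setminus\A_{-a,b}$ have intersecting closures.

\item[(A4)] \cite{ASW,AS} For $0<b<2\lambda$, the set $\A_{-(2\lambda-b),\,b}$ is constructed starting from a level line of $\Phi$ between any two prescribed boundary points. This line is an $\SLE_4(\rho_1;\rho_2)$ with $\rho_1,\rho_2\in(-2,0)$ and force points next to its starting point. It is a simple curve, and it hits both boundary arcs arbitrarily close to its starting point.
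\end{itemize}

The first generation of $\LL(\Phi)$ consists of the loops of $\A_{-2\lambda,2\lambda}$, each carrying the sign of its label. The next generations are obtained by repeating the construction inside each loop, with the field $\Phi$ minus the label. The unsigned loops form a nested $\CLE_4$.

\begin{thebibliography}{99}\small

\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).

\bibitem{AS} J. Aru and A. Sep\'ulveda. Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23 (2018).

\bibitem{ASW} J. Aru, A. Sep\'ulveda and W. Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} 18 (2019).

\bibitem{ADHLM1} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.

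\bibitem{ADHLM2} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

\bibitem{BH} S. Benoist and C. Hongler. The scaling limit of critical Ising interfaces is $\CLE_3$. \emph{Ann. Probab.} 47 (2019).

\bibitem{BdT} C. Boutillier and B. de Tili\`ere. Height representation of XOR-Ising loops via bipartite dimers. \emph{Electron. J. Probab.} 19 (2014).

\bibitem{DGPS} H. Duminil-Copin, A. Glazman, R. Peled and Y. Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{DLQ1} H. Duminil-Copin, M. Lis and W. Qian. Conformal invariance of double random currents I: identification of the limit. arXiv:2107.12985.

\bibitem{DLQ2} H. Duminil-Copin, M. Lis and W. Qian. Conformal invariance of double random currents II: tightness and properties in the discrete. arXiv:2107.12880.

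\bibitem{GL} A. Glazman and P. Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{GM} A. Glazman and I. Manolescu. Uniform Lipschitz functions on the triangular lattice have logarithmic variations. \emph{Comm. Math. Phys.} 381 (2021).

\bibitem{KN} W. Kager and B. Nienhuis. A guide to stochastic L\"owner evolution and its applications. \emph{J. Stat. Phys.} 115 (2004).

\bibitem{Nienhuis} B. Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.} 49 (1982).

\bibitem{OAI1} OpenAI. Gaussian free-field limits of weighted integer Lipschitz heights. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI. The joint scaling limit of critical Ashkin--Teller currents. Preprint, September 2026, \texttt{github.com/openai/math}.

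\bibitem{OAI3} OpenAI. The curve scaling limit of half-plane double dimers. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pom} C. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem{SS} O. Schramm and S. Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{Sheffield} S. Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147 (2009).

\bibitem{SW} S. Sheffield and W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176 (2012).

\bibitem{Smirnov} S. Smirnov. Towards conformal invariance of 2D lattice models. \emph{Proceedings of the ICM, Madrid 2006}, vol.~II.

\bibitem{Wilson} D. B. Wilson. XOR-Ising loops and the Gaussian free field. arXiv:1102.3782.

\end{thebibliography}

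\end{document}
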